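\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mmu}{\bar\mu}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness of symmetric structure in symmetric operator spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We prove that two separable symmetric spaces which generate isomorphic Banach spaces of operators over a semifinite factor generate the same space. For ideals of compact operators, this answers a question posed by Pe{\l}czy\'nski in 1979. The conclusion fails for non-separable Marcinkiewicz ideals.
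\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a symmetric space on the semi-axis and let $\M$ be a von Neumann algebra with a faithful normal semifinite trace $\tau.$ The corresponding {\it symmetric operator space} is
$$E(\M)=\{x:\ \mu(x)\in E\},\qquad\|x\|_E=\|\mu(x)\|_E,$$
where $x$ is $\tau$-measurable and $\mu(x)$ is its decreasing rearrangement (singular value function). We write $E(0,1)$ for the restriction of $E$ to $(0,1)$ and $\ell_E$ for the space of sequences $c$ with $\sum_kc_k\chi_{(k-1,k)}\in E.$ If $\M=B(H)$ with $H=\ell_2,$ then $E(\M)$ is the ideal $\C_E$ of operators whose singular values belong to $\ell_E.$ If $\M=\R$ is the hyperfinite ${\rm II}_1$ factor, then $E(\M)$ depends only on $E(0,1).$

Much of the geometry of these spaces can be read from rearrangements. Sukochev and Zanin \cite{SZ} used the dilations of $\mu(x)$ to decide when an orbit of $x$ under the absolute contractions is the closed convex hull of its extreme points. Their criterion also governs orbits in ideals \cite{KSZ} and the existence of singular traces \cite{SZ2}. The aim of this paper is to settle the opposite question: does the Banach space $E(\M)$ determine which rearrangements belong to it?

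For commutative algebras it does not. One Banach space may have uncountably many non-equivalent symmetric bases \cite[3.b]{LT}, and different symmetric spaces on $(0,1)$ may be isomorphic \cite{JMST}. In 1979, Pe{\l}czy\'nski asked whether separable ideals behave better (see \cite{A1,A2}):
\begin{equation}\label{question}
\mbox{does }\ \C_E\simeq\C_F\ \mbox{ imply }\ \C_E=\C_F\,?
\end{equation}
Here $\simeq$ denotes isomorphism of Banach spaces. The answer is known to be positive for the Schatten ideals \cite{AL}, and Arazy \cite{A1,A2} obtained it under additional assumptions on the sequence spaces. His decomposition technique is developed further in \cite{HSY}. Isometric versions of the question are solved in \cite{AC,HS}. To our knowledge, the general case of \eqref{question} has remained open.

We show (Theorem \ref{uniqueness}) that the answer is positive, and that it remains so in type ${\rm II}.$ If $E$ and $F$ are separable and $\M$ is any semifinite factor, then
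$$E(\M)\simeq F(\M)\quad\mbox{if and only if}\quad E(\M)=F(\M).$$
No Fatou property, convexity, concavity or condition on the Boyd indices is assumed. This is a consequence of two criteria, valid for an arbitrary semifinite algebra $\M$ (Theorems \ref{ideal theorem} and \ref{continuous theorem}).
\begin{enumerate}[i)]
\item If $\ell_F\neq\ell_2,$ then $\C_F$ embeds complementably into $E(\M)$ if and only if $\M$ is not finite and $\ell_E=\ell_F.$
\item If $F(0,1)\neq L_2(0,1),$ then $F(\R)$ embeds complementably into $E(\M)$ if and only if $\M$ is not of type ${\rm I}$ and $E(0,1)=F(0,1).$
\end{enumerate}
For commutative $\M,$ assertion i) is due to Gordon and Lewis \cite{GL,Lewis}. For $L_p$-spaces, the dependence of the Banach space on the type of the algebra is studied in \cite{HRS}.

Huang, Sukochev and Zanin \cite{HSZ} recently proved that $E(\R)\simeq Z_E^2(\R\bar\otimes B(H))$ whenever $E(0,1)$ and its K\"othe dual have the Kruglov property. The space $Z_E^2$ coincides with $E$ on $(0,1)$ and with $L_2$ at infinity. In the Appendix, we deduce that, for separable spaces, no other space can take the place of $Z_E^2.$ We also exhibit there a continuum of different, mutually isomorphic Marcinkiewicz ideals, so that separability cannot be omitted in \eqref{question}.

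The proofs rest on the following observation. A Gaussian matrix with independent rows and a Gaussian matrix with equal rows have very different singular values, although their individual rows have the same law. Suppose that an embedding sends different rows to different corners of $\M,$ or to different scales. The mean rearrangements of the rows then give the same lower bound for both matrices. If the embedding is complemented, this forces the norm to be Hilbertian. Thus, a complemented embedding of a non-Hilbertian space must stay at a fixed scale, where the norms of $E$ and $F$ can be compared.

Several ingredients are borrowed. Testing a matrix norm against two kinds of random matrices goes back to \cite{GL,Lewis}, and the asymptotic study of the images of matrix units to \cite{AL,A1}. Lemma \ref{decoupling} uses Fernique's rotation argument \cite{Fernique}. The alternative in Proposition \ref{dichotomy} is modelled on the commutative theory in \cite{JMST,Kalton}.

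Section 2 fixes the notation. Section 3 treats the mean rearrangement and makes the above observation precise. The main results are proved in Section 4.

\section{Preliminaries}

We refer to \cite{LT,FK,DDP,DPS} for the standard facts recalled here. Symmetric spaces are Banach spaces, normalized by $\|\chi_{(0,1)}\|_E=1.$ Equality of two such spaces means equality as sets, and the norms are then equivalent. The dilation $(\sigma_sf)(t)=f(t/s)$ has norm at most $\max\{1,s\}.$ The space $E$ is determined by the pair $E(0,1),$ $\ell_E.$ Every separable symmetric sequence space is of the form $\ell_E$ with separable $E$: one applies its norm to the sequence $(\int_{k-1}^k\mu(f))_{k\geq1}.$

{\it Throughout, $E$ and $F$ are separable.} Hence $E$ is fully symmetric, its norm is order continuous and dyadic step functions are dense in it. Its K\"othe dual $E^\times$ is fully symmetric too. Partial averaging operators are contractions in both spaces, so the norms of $E$ and $E^\times$ are dual to each other on the step functions with any given finite set of steps. On such a space of step functions, therefore,
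\begin{equation}\label{duality}
\|\cdot\|_{E^\times}\leq K\|\cdot\|_{F^\times}\quad\mbox{implies}\quad\|\cdot\|_F\leq K\|\cdot\|_E.
\end{equation}

For a projection $e,$ we set $e^\perp=1-e.$ We will constantly use the inequalities $\mu(axb)\leq\|a\|_\infty\|b\|_\infty\mu(x)$ and
\begin{equation}\label{mu}
\mu(s+t;x+y)\leq\mu(s;x)+\mu(t;y),\qquad\mu(t+2\tau(e);x)\leq\mu(t;e^\perp xe^\perp),
\end{equation}
\begin{equation}\label{holder}
|\tau(xy)|\leq\int_0^\infty\mu(x)\mu(y)\leq\|x\|_E\|y\|_{E^\times}.
\end{equation}
The trace identifies $E(\M)^*$ with $E^\times(\M).$ If $x\in E(\M),$ then $\mu(\infty;x)=0$ and $\|x-p_mxp_m\|_E\to0$ for all projections $p_m\uparrow1.$ Trace-preserving conditional expectations are contractions in $E(\M).$

Let $r_k$ be independent random signs. There is an absolute constant $A$ with the following two properties. For every finite sequence $z_k\in L_1(\M),$ we have the cotype $2$ inequality \cite{TJ}
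\begin{equation}\label{cotype}
\Big(\sum\|z_k\|_1^2\Big)^{1/2}\leq A\,\E\Big\|\sum r_kz_k\Big\|_1.
\end{equation}
By \cite{LPP}, there is also a decomposition $z_k=\alpha_k+\beta_k$ with
\begin{equation}\label{khintchine}
\Big\|\Big(\sum\alpha_k^*\alpha_k\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum\beta_k\beta_k^*\Big)^{1/2}\Big\|_1\leq A\,\E\Big\|\sum r_kz_k\Big\|_1.
\end{equation}
Finally, an $n\times n$ matrix with independent real standard Gaussian entries has expected operator norm at most $2\sqrt n$ (see \cite{DS}).

{\it In all lemmas and propositions, $\M$ has no minimal projections.} We write $\bigoplus f_k$ for a sum of disjoint copies of the functions $f_k.$ A finite family of intervals in $(0,\infty)$ is called {\it lacunary} if its non-empty members can be listed as $(a_k,b_k)$ with $6b_k\leq a_{k+1}.$ Part ii) of the next lemma is the usual diagonal argument.

\begin{lem}\label{diagonal} Let $G=E$ or $G=E^\times,$ and let $x,x_1,\ldots,x_n\in G(\M).$
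\begin{enumerate}[i)]
\item For every projection $e$ and every $t>0,$ there is a projection $R\leq e^\perp$ such that $\tau(R)\leq2t$ and $\mu(RxR)\geq\frac12\mu(e^\perp xe^\perp)$ on $(0,t).$
\item If $R_k$ are pairwise orthogonal projections, then
$$\Big\|\bigoplus\mu(R_kx_kR_k)\Big\|_G\leq\E\Big\|\sum r_kx_k\Big\|_G.$$
\item If bounded intervals $W_k$ form a lacunary family, then
$$\Big\|\sum\mu(x_k)\chi_{W_k}\Big\|_G\leq2\,\E\Big\|\sum r_kx_k\Big\|_G.$$
\end{enumerate}
\end{lem}

\begin{proof} i) We may assume that $x=e^\perp xe^\perp.$ Set $\lambda=\mu(t;x).$ If $\lambda=0,$ let $Q$ be the support of $|x|.$ Otherwise, take a projection $Q$ of trace $t$ with $\chi_{(\lambda,\infty)}(|x|)\leq Q\leq\chi_{(\lambda/2,\infty)}(|x|).$ Then $\mu(xQ)\geq\frac12\mu(x)$ on $(0,t).$ Let $R$ be the join of $Q$ and the left support of $xQ.$

ii) If $r_k'$ is an independent copy of the signs, then
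$$\sum R_kx_kR_k=\E\Big(\sum r_kr_k'R_k\Big)\Big(\sum r_kx_k\Big)\Big(\sum r_k'R_k\Big).$$

iii) Discarding the empty intervals does not increase the right-hand side, so let $W_k=(a_k,b_k)$ with $6b_k\leq a_{k+1}.$ Choose $R_k$ successively by i), with $x=x_k,$ $t=b_k$ and $e=\sum_{l<k}R_l.$ Since $2\tau(e)\leq4\sum_{l<k}b_l\leq a_k,$ \eqref{mu} gives $\mu(s;R_kx_kR_k)\geq\frac12\mu(s+a_k;x_k)$ for $s<b_k.$ Now apply ii).
\end{proof}

For $x\in E(\M),$ $y\in E^\times(\M)$ and a projection $P,$ set
$$\langle x,y\rangle_P=\tau(P^\perp xP^\perp y).$$
This expression is symmetric in $x$ and $y.$

\begin{lem}\label{window} Let $P\leq P'$ be projections. Set $D=P'-P,$ $\tilde x=P^\perp xP^\perp$ and $\tilde y=P^\perp yP^\perp.$ Then $|\langle x,y\rangle_P-\langle x,y\rangle_{P'}|$ does not exceed either of the quantities
$$2\int_0^{\tau(D)}\mu(\tilde x)\mu(\tilde y),\qquad(\|Dx\|_1+\|xD\|_1)\|\tilde y\|_\infty.$$
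\end{lem}

\begin{proof} The difference equals $\tau(D\tilde x\cdot\tilde y)+\tau(P'^\perp\tilde xD\cdot\tilde y).$ The rearrangements of $D\tilde x=DxP^\perp$ and of $P'^\perp\tilde xD=P'^\perp xD$ are at most $\mu(\tilde x)\chi_{(0,\tau(D))}.$ Both estimates follow.
\end{proof}

\section{The mean rearrangement and its properties}

A {\it Gaussian sum} is a finite sum $X=\sum_lg_lx_l,$ where $x_l\in(L_1+L_\infty)(\M)$ and $g_l$ are independent real standard Gaussian variables. Its {\it mean rearrangement} is the decreasing function
$$\mmu(t;X)=\E\,\mu(t;X),\quad t>0.$$
Although $\mu(t;\cdot)$ is not a norm, it concentrates well enough for the following estimate.

\begin{lem}\label{decoupling} There is an absolute constant $A_0\geq1$ such that, for all Gaussian sums $X,Y$ (however dependent) and all $0<b\leq\infty,$
$$\E\int_0^b\mu(X)\mu(Y)\leq A_0\int_0^b\mmu(X)\mmu(Y).$$
\end{lem}

\begin{proof} Fix $t>0.$ Set $M=4\mmu(t;X)$ and $\pi_k=\mathbb P\{\mu((k+1)t;X)>3^kM\},$ so that $\pi_0\leq\frac14.$ If $X'$ is an independent copy of $X,$ then $X_\pm=(X\pm X')/\sqrt2$ are also independent copies of $X.$ We have $X_+=\sqrt2X-X_-=\sqrt2X'+X_-.$ Suppose that $\mu(t;X_-)\leq M$ and $\mu((k+2)t;X_+)>3^{k+1}M.$ By \eqref{mu}, both $\mu((k+1)t;X)$ and $\mu((k+1)t;X')$ then exceed $3^kM.$ Hence $\frac34\pi_{k+1}\leq\pi_k^2,$ and so $\pi_k\leq3^{-2^k}.$ Since $t$ is arbitrary, the inequality
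$$\mu(t;X)\leq4\cdot3^k\,\mmu\Big(\frac t{k+1};X\Big)$$
fails with probability at most $3^{-2^k}.$ The same is true for $Y.$

Consider the least $k\geq0$ for which the inequality holds for both $X$ and $Y.$ It takes the value $k$ with probability at most $\kappa_k,$ where $\kappa_0=1$ and $\kappa_k=2\cdot3^{-2^{k-1}}$ for $k\geq1.$ Thus,
$$\E\,\mu(X)\mu(Y)\leq16\sum_{k\geq0}9^k\kappa_k\,\sigma_{k+1}\big(\mmu(X)\mmu(Y)\big).$$
Integrating over $(0,b),$ we obtain the assertion with $A_0=16\sum_k9^k(k+1)\kappa_k.$
\end{proof}

Let $|\cdot|$ be a symmetric norm on $\mathbb R^n$ which equals $1$ on the unit vectors, and let $|\cdot|'$ be the dual norm. We extend both norms to matrices by means of singular values, and we set
$$\Delta=\max_{c\neq0}\max\Big\{\frac{|c|}{\|c\|_2},\frac{\|c\|_2}{|c|}\Big\}.$$
A family of pairs $x_{kl}\in E(\M),$ $y_{kl}\in E^\times(\M),$ $1\leq k,l\leq n,$ is called a {\it $C$-array} if
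$$\Big\|\sum a_{kl}x_{kl}\Big\|_E\leq C|a|,\qquad\Big\|\sum a_{kl}y_{kl}\Big\|_{E^\times}\leq C|a|'$$
for every real matrix $a.$ The transpose of a $C$-array is a $C$-array. With the $k$-th row we associate the Gaussian sums
\begin{equation}\label{rows}
X_k=X_k(g)=\frac1{\sqrt n}\sum_lg_lx_{kl},\qquad Y_k=Y_k(g)=\frac1{\sqrt n}\sum_lg_ly_{kl}.
\end{equation}

The next proposition is the key to all our results. Its third case is essentially the argument of Gordon and Lewis.

\begin{prop}\label{key} Given a $C$-array, define $\delta_1,\ldots,\delta_n$ in one of the following ways.
\begin{enumerate}[i)]
\item $\delta_k=\int_{W_k}\mmu(X_k)\mmu(Y_k),$ where the bounded intervals $W_k$ form a lacunary family.
\item $\delta_k=|\frac1n\sum_l\tau(P_kx_{kl}P_ky_{kl})|,$ where $P_k$ are pairwise orthogonal projections.
\item $\delta_k=\frac1n\sum_l|\tau(ex_{kl}y_{kl})|,$ where $e$ is an abelian projection of finite trace.
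\end{enumerate}
Then $\frac1n\sum_k\delta_k\leq A_1C^2/\Delta,$ where $A_1$ is an absolute constant.
\end{prop}

\begin{proof} Fix $c,d\in\mathbb R^n_+.$ Let $g^1,\ldots,g^n$ be standard Gaussian vectors in $\mathbb R^n,$ independent of the signs $r_k.$ Let $\Gamma$ be the matrix with rows $n^{-1/2}r_kc_kg^k.$ If the vectors $g^k$ are independent, then $\E|\Gamma|\leq2|c|.$ If they are all equal, then $\Gamma$ has rank at most one and $\E|\Gamma|\leq\|c\|_2.$ Choosing the better of these two joint laws, we get
$$\xi=\sum_kr_kc_kX_k(g^k),\qquad\E\|\xi\|_E\leq2C\min\{|c|,\|c\|_2\}.$$
In the same way, and independently of $\xi,$ we construct
$$\zeta=\sum_kr'_kd_kY_k(h^k),\qquad\E\|\zeta\|_{E^\times}\leq2C\min\{|d|',\|d\|_2\}.$$
We claim that, in all three cases,
\begin{equation}\label{claim}
\sum_kc_kd_k\delta_k\leq9A_0\,\E\|\xi\|_E\,\E\|\zeta\|_{E^\times}.
\end{equation}

i) The random functions $u=\sum c_k\mu(X_k(g^k))\chi_{W_k}$ and $v=\sum d_k\mu(Y_k(h^k))\chi_{W_k}$ are independent. Whichever joint laws were chosen,
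$$\sum c_kd_k\delta_k=\E\int uv\leq\E\|u\|_E\,\E\|v\|_{E^\times}.$$
It remains to apply Lemma \ref{diagonal} iii) for fixed values of the Gaussian vectors.

ii) By \eqref{holder} and Lemma \ref{decoupling},
$$\delta_k=|\E\,\tau(P_kX_kP_kY_k)|\leq A_0\int_0^\infty\mmu(P_kX_kP_k)\mmu(P_kY_kP_k).$$
We repeat the previous argument with $u=\bigoplus c_k\mu(P_kX_k(g^k)P_k)$ and $v=\bigoplus d_k\mu(P_kY_k(h^k)P_k),$ defined on $n$ copies of the semi-axis, and use Lemma \ref{diagonal} ii).

iii) Identify $e\M e$ with an algebra of functions. Set $[x]=(exx^*e)^{1/2}$ and $[y]'=(ey^*ye)^{1/2}.$ At almost every point, $[\,\cdot\,]$ is a Hilbertian seminorm on the span of the $x_{kl}.$ For Gaussian or Rademacher sums in a Hilbert space, the fourth moment is at most three times the square of the second one. Applying this first to the Gaussian variables and then to the signs, we get $\E[\xi]^4\leq9(\E[\xi]^2)^2.$ The variables $r_kg^k_l$ are orthonormal, so H\"older's inequality gives
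$$U:=\Big(\frac1n\sum_{k,l}c_k^2[x_{kl}]^2\Big)^{1/2}=(\E[\xi]^2)^{1/2}\leq3\,\E[\xi].$$
The function $V,$ defined likewise by $d_k$ and $[y_{kl}]',$ satisfies $V\leq3\,\E[\zeta]'.$ Since $|exye|\leq[x][y]'$ pointwise, we have $\sum c_kd_k\delta_k\leq\tau(UV)\leq9\,\E\,\tau([\xi][\zeta]').$ Now \eqref{claim} follows from \eqref{holder}.

Set $\delta=\frac1n\sum\delta_k.$ Averaging over simultaneous permutations of $c$ and $d,$ we obtain
$$\delta\sum c_kd_k\leq36A_0C^2\min\{|c|,\|c\|_2\}\min\{|d|',\|d\|_2\}.$$
The choice $d=c$ gives $\delta\|c\|_2\leq36A_0C^2|c|.$ The choice of $d$ norming $c$ gives $\delta|c|\leq36A_0C^2\|c\|_2.$
\end{proof}

From now on, $\lim$ denotes the limit along a fixed free ultrafilter on $\mathbb N.$ The following lemma will supply arrays to which Proposition \ref{key} applies.

\begin{lem}\label{selection} Let $\Phi_{ij}(m),$ $i,j,m\in\mathbb N,$ be a bounded family in $\mathbb C$ or in $\mathbb C^2.$ Set
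$$u_1=\lim_m\lim_i\lim_j\Phi_{ij}(m),\quad u_2=\lim_i\lim_m\lim_j\Phi_{ij}(m),\quad u_3=\lim_i\lim_j\lim_m\Phi_{ij}(m).$$
Let $\nu\in\{1,2\},$ $\eps>0$ and $n,L\in\mathbb N.$ There exist an $n\times n$ submatrix of $(\Phi_{ij})$ or of its transpose, and integers $s_1<t_1<\ldots<s_n<t_n$ with gaps at least $L,$ such that every entry $\Phi$ of the $k$-th row satisfies
$$|\Phi(s_k)-u_\nu|<\eps,\qquad|\Phi(t_k)-u_{\nu+1}|<\eps.$$
\end{lem}

\begin{proof} Write $u\approx u'$ for $|u-u'|<\eps.$ Each index below is chosen from a member of the ultrafilter, so it may be taken arbitrarily large.

Let $\nu=1.$ For $k=1,\ldots,n$ in turn, choose $s_k$ with $\lim_i\lim_j\Phi_{ij}(s_k)\approx u_1.$ Next choose $i_k$ with $\lim_j\Phi_{i_kj}(s_k)\approx u_1$ and $\lim_m\lim_j\Phi_{i_kj}(m)\approx u_2.$ Then choose $t_k$ with $\lim_j\Phi_{i_kj}(t_k)\approx u_2.$ Finally, choose $n$ values of $j$ which suit all these rows.

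Let $\nu=2.$ First fix $n$ values of $i$ with $\lim_m\lim_j\Phi_{ij}(m)\approx u_2$ and $\lim_j\lim_m\Phi_{ij}(m)\approx u_3.$ For $k=1,\ldots,n$ in turn, and for all these $i$ at once, choose $s_k$ with $\lim_j\Phi_{ij}(s_k)\approx u_2.$ Next choose $j_k$ with $\Phi_{ij_k}(s_k)\approx u_2$ and $\lim_m\Phi_{ij_k}(m)\approx u_3.$ Then choose $t_k$ with $\Phi_{ij_k}(t_k)\approx u_3.$ Transpose the resulting submatrix.
\end{proof}

\section{Main results}

We begin with a reduction. Suppose that a separable Banach space $\mathcal X$ embeds complementably into $E(\M).$ Thus, there are bounded operators
\begin{equation}\label{TS}
T:\mathcal X\to E(\M),\qquad S:E(\M)\to\mathcal X,\qquad ST=1.
\end{equation}
Since $E(\M)$ is complemented in $E(\M\bar\otimes L_\infty(0,1)),$ we may assume that $\M$ has no minimal projections. The range of $T$ lies in $E(e\M e),$ where $e$ is a countable join of projections of finite trace. Hence, we may also assume that $\M$ is $\sigma$-finite. Both steps preserve the class of finite algebras and the class of type ${\rm I}$ algebras.

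\subsection{The case of the ideal $\C_F$}

In this subsection, $|\cdot|$ is the norm of $\ell_F$ and $\Delta_n$ is the constant $\Delta$ of its restriction to $\mathbb R^n.$ If $\ell_F\neq\ell_2,$ then $\Delta_n\to\infty.$ An infinite family is a $C$-array if all its finite square subfamilies are.

\begin{prop}\label{fixed scale} Let $\ell_F\neq\ell_2$ and let $(x_{ij},y_{ij})_{i,j\geq1}$ be a $C$-array such that
$$\theta=\lim_i\lim_j\tau(x_{ij}y_{ij})\neq0.$$
Then $\tau(1)=\infty$ and $\ell_E=\ell_F.$
\end{prop}

\begin{proof} For an entry $(x,y)$ of the array and $s>0,$ set
$$e_s=\chi_{(\mu(s;x),\infty)}(|x|)\vee\chi_{(\mu(s;y),\infty)}(|y|),$$
$$f(s)=\langle x,y\rangle_{e_s},\qquad h(s)=s\mu(s;x)\mu(s;y).$$
The projections $e_s$ increase with $s,$ and $\tau(e_s)\leq2s.$ If $P\geq e_s,$ then $\|P^\perp xP^\perp\|_\infty\leq\mu(s;x),$ and similarly for $y.$ By Lemma \ref{window},
\begin{equation}\label{stability}
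|\langle x,y\rangle_P-f(s)|\leq2\,\frac{\tau(P-e_s)}s\,h(s),\qquad P\geq e_s.
\end{equation}
By \eqref{holder}, $|f|\leq C^2$ and $\sum_{m\in\mathbb Z}h(2^m)\leq2C^2.$ Lemma \ref{window} shows that $f(s)\to\tau(xy)$ as $s\to0.$ As $s\to\infty,$ order continuity gives
$$|f(s)|\leq C\|\min\{\mu(x),\mu(s;x)\}\|_E\to0.$$
Denote by $\bar f$ and $\bar h$ the pointwise limits $\lim_i\lim_j$ of the functions $f=f_{ij}$ and $h=h_{ij}.$

{\it Step 1. We have $\lim_m\bar f(2^{-m})=\theta$ and $\lim_m\bar f(2^m)=0.$}

Fix a sign and apply Lemma \ref{selection} to $\Phi_{ij}(m)=(f_{ij}(2^{\pm m}),h_{ij}(2^{\pm m})).$ It suffices to prove that $u_1=u_2=u_3.$ The second coordinates of these points vanish, because the bound for $\sum_mh(2^m)$ passes to pointwise limits. Suppose that $\rho=|u_\nu-u_{\nu+1}|>0.$ Fix $n,$ then a small $\eps>0,$ and then a large $L.$

Let $(x_l,y_l),$ $1\leq l\leq n,$ be the $k$-th row given by the lemma. Let $a<b$ be the numbers $2^{\pm s_k},$ $2^{\pm t_k}.$ Let $P$ and $P'$ be the joins, over this row, of the projections $e_a$ and $e_b$ respectively. Then $\tau(P)\leq2na$ and $\tau(P')\leq2nb.$ By \eqref{stability},
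$$|\E\langle X_k,Y_k\rangle_P-\E\langle X_k,Y_k\rangle_{P'}|\geq\rho-2\eps-8n\eps.$$
Set $\tilde X=P^\perp X_kP^\perp$ and $\tilde Y=P^\perp Y_kP^\perp.$ By Lemmas \ref{window} and \ref{decoupling}, the left-hand side is at most $2A_0\int_0^{2nb}\mmu(\tilde X)\mmu(\tilde Y).$ Moreover, by \eqref{holder},
$$\mmu(\tilde X)\mmu(\tilde Y)\leq n\max_{l,l'}\mu(a;x_l)\mu(a;y_{l'})\leq\frac{nC^2}a.$$
Hence, for $W_k=(\eps a,2nb)$ and sufficiently small $\eps,$
$$\int_{W_k}\mmu(X_k)\mmu(Y_k)\geq\frac{\rho-2\eps-8n\eps}{2A_0}-nC^2\eps\geq\frac\rho{4A_0}.$$
If $2^L\geq12n/\eps,$ then the family $W_k$ is lacunary. Proposition \ref{key} i) now gives $\rho\leq4A_0A_1C^2/\Delta_n.$ This is false for large $n.$

{\it Step 2. One of the two families leaves every projection of finite trace.}

Since $\ell_F\neq\ell_2,$ one of the norms $|\cdot|,$ $|\cdot|'$ dominates no positive multiple of $\|\cdot\|_2.$ The rest of the proof is symmetric in $x$ and $y,$ so let it be $|\cdot|.$ We claim that
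\begin{equation}\label{local}
\lim_i\lim_j(\|px_{ij}\|_1+\|x_{ij}p\|_1)=0\quad\mbox{whenever }\tau(p)<\infty.
\end{equation}
Otherwise, there are entries $x_1,x_2,\ldots$ in distinct rows and distinct columns with, say, $\inf_k\|px_k\|_1>0.$ For every finite sequence $c,$
$$\Big\|\sum r_kc_kpx_k\Big\|_1\leq\max\{1,\tau(p)\}\Big\|\sum r_kc_kx_k\Big\|_E\leq\max\{1,\tau(p)\}\,C|c|.$$
In view of \eqref{cotype}, this contradicts the choice of the norm.

{\it Step 3. There are $a,\eta>0$ such that, whenever $\tau(p)<\infty,$ some entries with both indices arbitrarily large satisfy}
\begin{equation}\label{escape}
\mu(a;p^\perp xp^\perp)\geq\eta,\qquad\mu(a;p^\perp yp^\perp)\geq\eta.
\end{equation}

In this step, $a,b,B,s$ are integer powers of $2.$ Set $\eps=|\theta|/26.$ By Step 1, we can fix $a<1<b$ with $|\bar f(a)-\theta|<\eps,$ $\bar h(a)<\eps$ and $\sum_{s\geq b}\bar h(s)<\eps.$ Given $p,$ choose $B\geq\max\{b,\tau(p)\}$ with $|\bar f(B)|<\eps.$ All entries satisfy $\mu(a;x),\mu(a;y)\leq C/a.$ Using \eqref{local}, take an entry, with indices as large as we wish, for which the numbers
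$$|f(a)-\theta|,\quad|f(B)|,\quad h(a),\quad\sum_{b\leq s\leq2B}h(s),\quad(\|px\|_1+\|xp\|_1)\mu(a;y)$$
are all less than $\eps.$

Set $P_0=e_a+p\wedge e_a^\perp,$ $P=e_a\vee p$ and $P'=e_B\vee p.$ Then $e_a\leq P_0\leq P\leq P'.$ The second estimate of Lemma \ref{window} gives $|f(a)-\langle x,y\rangle_{P_0}|<\eps.$ Since $\tau(P-e_a)\leq\tau(p)$ and $\tau(p\wedge e_a^\perp)\geq\tau(p)-\tau(e_a),$ we have $\tau(P-P_0)\leq2a.$ The first estimate therefore gives $|\langle x,y\rangle_{P_0}-\langle x,y\rangle_P|\leq4h(a)<4\eps.$ By \eqref{stability}, $|\langle x,y\rangle_{P'}-f(B)|<2\eps.$ Consequently,
\begin{align*}
|\theta|-9\eps&\leq|\langle x,y\rangle_P-\langle x,y\rangle_{P'}|\leq2\int_0^{3B}\mu(P^\perp xP^\perp)\mu(P^\perp yP^\perp)\\
&\leq2h(a)+2b\,\mu(a;p^\perp xp^\perp)\mu(a;p^\perp yp^\perp)+2\sum_{b\leq s\leq2B}h(s).
\end{align*}
Thus, the product of the two quantities in \eqref{escape} is at least $|\theta|/4b.$ Each of them is at most $C/a,$ so \eqref{escape} holds with $\eta=a|\theta|/4bC.$

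{\it Step 4. Conclusion.} Since \eqref{escape} fails for $p=1,$ we have $\tau(1)=\infty.$ Using Step 3 and Lemma \ref{diagonal} i) alternately, we find entries $x_k$ in distinct rows and columns and pairwise orthogonal projections $R_k$ of finite trace with $\mu(R_kx_kR_k)\geq\frac\eta2\chi_{(0,a)}.$ By Lemma \ref{diagonal} ii), for every finite sequence $c,$
$$\frac\eta2\Big\|\sum c_k\chi_{((k-1)a,ka)}\Big\|_E\leq C|c|.$$
After a dilation, $\|c\|_{\ell_E}\leq K\|c\|_{\ell_F}$ with $K=2C/a\eta.$ The same argument for $y$ gives $\|c\|_{\ell_{E^\times}}\leq K\|c\|_{\ell_{F^\times}}.$ By \eqref{duality} and separability, $\ell_E=\ell_F.$
\end{proof}

\begin{thm}\label{ideal theorem} Let $E$ and $F$ be separable symmetric spaces and let $\M$ be a semifinite von Neumann algebra. If $\ell_F\neq\ell_2,$ then the following conditions are equivalent.
\begin{enumerate}[i)]
\item $\C_F$ is isomorphic to a complemented subspace of $E(\M).$
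\item $\M$ is not a finite algebra and $\ell_E=\ell_F.$
\end{enumerate}
\end{thm}

\begin{proof} $(ii)\Rightarrow(i)$ The algebra $\M$ contains an infinite system of non-zero matrix units whose diagonal projections have finite trace. They span a copy of $\C_E,$ which is complemented by a compression followed by a conditional expectation.

$(i)\Rightarrow(ii)$ Take $T$ and $S$ as in \eqref{TS}. Let $x_{ij}$ be the image under $T$ of the $(i,j)$-th matrix unit. Let $y_{ij}\in E^\times(\M)$ represent the functional $x\mapsto(Sx)_{ij}.$ This is a $C$-array with $C=\max\{\|T\|,\|S\|\}$ and $\tau(x_{ij}y_{ij})=1.$ By Proposition \ref{fixed scale}, $\ell_E=\ell_F.$

Suppose that $\M$ is finite. Then there are central projections $z_m\uparrow1$ of finite trace. Apply Lemma \ref{selection} to $\Phi_{ij}(m)=\tau(z_mx_{ij}y_{ij}),$ with $\eps=\frac18.$ Clearly, $u_3=1.$ Proposition \ref{fixed scale}, applied in the algebras $z_m\M,$ shows that $u_1=0.$ Hence $|u_\nu-u_{\nu+1}|\geq\frac12$ for some $\nu.$ Proposition \ref{key} ii) with $P_k=z_{t_k}-z_{s_k}$ gives $\frac14\leq A_1C^2/\Delta_n$ for every $n,$ which is impossible.
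\end{proof}

\subsection{The case of the space $F(\R)$}

For $c\in\mathbb R^n,$ set
$$f_c=\sum_kc_k\chi_{(\frac{k-1}n,\frac kn)},\qquad\phi_n=\|\chi_{(0,1/n)}\|_F,\qquad|c|=\phi_n^{-1}\|f_c\|_F.$$
The dual norm is $|d|'=n\phi_n\|f_d\|_{F^\times}.$ In this subsection, $\Delta_n$ is the constant $\Delta$ of this norm. Suppose that the sequence $\Delta_n$ is bounded. Taking $c=(1,\ldots,1),$ we see that $\sqrt n\phi_n$ is bounded above and below, and it follows that $F(0,1)=L_2(0,1).$

The next proposition deals with embeddings which do not concentrate on projections of small trace. Its two cases correspond to the Gaussian part and the jump part of a sum of many small independent terms.

\begin{prop}\label{dichotomy} Let $C,\eps>0.$ Suppose that, for every $N=2^j,$ there are operators $z_a,w_a,$ $1\leq a\leq N,$ with the following properties.
\begin{enumerate}[i)]
\item For $c\in\mathbb R^N,$ the norms of $\sum c_az_a$ in $E(\M)$ and in $L_1(\M)$ are at most $C\|f_c\|_F.$ The norms of $\sum c_aw_a$ in $E^\times(\M)$ and in $L_1(\M)$ are at most $C\|f_c\|_{F^\times}.$
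\item $\Re\sum_a\tau(z_aw_a)\geq\frac12+2\,\E\int_0^\eps\mu(\sum r_az_a)\mu(\sum r_aw_a).$
\end{enumerate}
Then $F(0,1)=L_2(0,1)$ or $F(0,1)=E(0,1).$
\end{prop}

\begin{proof} All constants in this proof are independent of $N.$ By i), the four square functions which \eqref{khintchine} provides for $(z_a)$ and $(w_a)$ are bounded in $L_1(\M).$ Let $P_1$ be the join of their spectral projections for $(\lambda_0,\infty),$ where $\lambda_0$ is so large that $\tau(P_1)\leq\eps/2.$ We have
$$\sum\|\alpha_aP_1^\perp\|_2^2\leq\lambda_0\Big\|\Big(\sum\alpha_a^*\alpha_a\Big)^{1/2}\Big\|_1,$$
and similarly for $P_1^\perp\beta_a.$ Hence, after $z_a$ and $w_a$ are compressed by $P_1^\perp$ on both sides, the operator
$$D=\sum_a(z_a^*z_a+z_az_a^*+w_a^*w_a+w_aw_a^*)$$
has bounded trace. For a large constant $K,$ the projection $P=P_1+\chi_{(K,\infty)}(D)$ has trace at most $\eps.$ We replace $z_a,w_a$ by $P^\perp z_aP^\perp,P^\perp w_aP^\perp$ and redefine $D$ accordingly. Condition i) is preserved. By ii) and Lemma \ref{window}, applied to the pair $0\leq P$ and to the original random sums, we now have
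\begin{equation}\label{bounded}
\|D\|_1\leq K,\qquad\|D\|_\infty\leq K,\qquad\sum_a\int_0^\infty\mu(z_a)\mu(w_a)\geq\frac12.
\end{equation}
Set
$$\gamma_N(\eta)=\sum_a\|z_a\chi_{[0,\eta]}(|z_a|)\|_2^2,\qquad\gamma(\eta)=\lim_j\gamma_{2^j}(\eta),\qquad\gamma=\inf_{\eta>0}\gamma(\eta).$$
Define $\gamma'$ in the same way by means of $w_a.$ ``Most $N$'' refers to the ultrafilter.

$(a)$ Suppose that $\gamma>0$ and $\gamma'>0.$ Fix $\eta_1$ with $K(\gamma(\eta_1)-\gamma)<\gamma^2/64.$ Let $f$ be a step function on $(0,1)$ with $\|f\|_2=1.$ Fix $0<\eta_0<\eta_1$ with $\eta_0^2\|f\|_4^4\leq K.$ Let $\xi_a$ be independent symmetric random variables with $|\xi_a|$ distributed as $|f|.$ Split $z_a=s_a+s_a'+s_a''$ according to the spectral projections of $|z_a|$ for $[0,\eta_0],$ $(\eta_0,\eta_1]$ and $(\eta_1,\infty).$ This splits $Z=\sum\xi_az_a$ as $V+V'+V''.$ For most $N,$
$$\frac\gamma2\leq\E\|V\|_2^2\leq K,\qquad\E\|V'\|_2^2\leq\frac{\gamma^2}{64K},\qquad\E\|V''\|_1\leq\frac K{\eta_1}\|f\|_1.$$
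Expanding the fourth moment and using $|\tau(s_a^*s_bs_a^*s_b)|\leq\|s_a^*s_b\|_2^2,$ we obtain
$$\E\|V\|_4^4\leq\Big\|\sum s_a^*s_a\Big\|_2^2+2\Big\|\sum s_as_a^*\Big\|_2^2+\|f\|_4^4\sum\|s_a\|_4^4\leq4K^2.$$
Set $\lambda=4K/\sqrt\gamma$ and $V_0=V\chi_{[0,\lambda]}(|V|).$ Then
$$\E\,\tau(VV_0^*)\geq\frac\gamma2-\frac{4K^2}{\lambda^2}=\frac\gamma4,\qquad|\E\,\tau(V'V_0^*)|\leq\frac\gamma8.$$
Since $V+V'=Z-V''$ and $\|V_0\|_\infty\leq\lambda,$ it follows that
$$\frac\gamma{8\lambda}\leq\E\|Z\|_1+\E\|V''\|_1\leq C\,\E\|f_\xi\|_F+\frac K{\eta_1}\|f\|_F.$$
By the law of large numbers, $\mu(f_\xi)\leq\sigma_2\mu(f)$ with probability tending to $1$ as $N\to\infty.$ Also, $|f_\xi|\leq\|f\|_\infty.$ Hence $\limsup_N\E\|f_\xi\|_F\leq2\|f\|_F.$ As $\lambda$ and $\eta_1$ do not depend on $f,$ the norm of $F$ dominates a multiple of the $L_2$-norm on step functions on $(0,1).$ Since $\gamma'>0,$ so does the norm of $F^\times.$ By \eqref{duality}, $F(0,1)=L_2(0,1).$

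$(b)$ Suppose that $\gamma=0$; the case $\gamma'=0$ is symmetric. Fix $\eta_1$ with $K\gamma(\eta_1)<1/64$ and set $\eta=\min\{\eta_1,\eta_1/8K\}.$ Consider the last sum in \eqref{bounded}, for most $N.$ The pairs $(a,t)$ with $\mu(t;z_a)\leq\eta_1$ contribute at most $\frac18,$ by the Cauchy--Schwarz inequality. The remaining pairs with $\mu(t;w_a)\leq\eta$ contribute at most $\eta K/\eta_1\leq\frac18.$ Let $t_a$ be the length of the interval on which both $\mu(z_a)$ and $\mu(w_a)$ exceed $\eta.$ Since $\mu(z_a)\mu(w_a)\leq K,$ we get $\sum t_a\geq1/4K.$ On the other hand,
$$\eta^2t_a\leq\|z_a\|_E\|w_a\|_{E^\times}\leq C^2/N.$$
Hence, for some constant $\kappa\in(0,1),$ at least $2\kappa N$ indices satisfy $t_a\geq2\kappa/N.$ Call them good.

Let $e$ be a projection with $\tau(e)\leq\kappa^2\eta^2/4K.$ Then
$$\sum_a\|z_a-e^\perp z_ae^\perp\|_2^2\leq\tau(eD)\leq\kappa^2\eta^2/4.$$
Among any $\kappa N$ or more good indices, there is therefore one with $\mu(\kappa/N;z_a-e^\perp z_ae^\perp)\leq\eta/2.$ By \eqref{mu} and Lemma \ref{diagonal} i), there is a projection $R_a\leq e^\perp$ with
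$$\tau(R_a)\leq\frac{2\kappa}N,\qquad\mu(R_az_aR_a)\geq\frac\eta4\chi_{(0,\kappa/N)}.$$
Starting from $e=0,$ we repeatedly select an unused good index in this way and add $R_a$ to $e.$ This produces pairwise orthogonal projections $R_a,$ $a\in J,$ where $J$ has at least $\kappa'N$ elements and $\kappa'>0$ is a constant. By Lemma \ref{diagonal} ii),
$$\frac\eta4\|\sigma_\kappa f_c\|_E\leq C\|f_c\|_F$$
for every $c$ supported in $J.$ By symmetry, the same holds for every $c$ whose support has at most as many elements as $J.$ Every $c\in\mathbb R^N$ is a disjoint sum of a bounded number of such vectors. Thus $\|f_c\|_E\leq K'\|f_c\|_F$ for a constant $K'.$ The same argument for $w_a$ gives $\|f_c\|_{E^\times}\leq K'\|f_c\|_{F^\times}.$ Since $N$ can be arbitrarily large, \eqref{duality} implies that $E(0,1)=F(0,1).$
\end{proof}

\begin{thm}\label{continuous theorem} Let $E$ and $F$ be separable symmetric spaces and let $\M$ be a semifinite von Neumann algebra. If $F(0,1)\neq L_2(0,1),$ then the following conditions are equivalent.
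\begin{enumerate}[i)]
\item $F(\R)$ is isomorphic to a complemented subspace of $E(\M).$
\item $\M$ is not of type ${\rm I}$ and $E(0,1)=F(0,1).$
\end{enumerate}
\end{thm}

\begin{proof} $(ii)\Rightarrow(i)$ Some corner of $\M$ of finite trace has type ${\rm II}_1,$ and so contains a unital copy of $\R.$ We use a compression and a conditional expectation, as before.

$(i)\Rightarrow(ii)$ Take $T$ and $S$ as in \eqref{TS} and set $C=\max\{\|T\|,\|S\|\}.$ Let $\tr$ be the normalized trace on $\R.$ For $u\in\R,$ let $T'u\in E^\times(\M)$ represent the functional $x\mapsto\tr(u^*Sx).$ Fix projections $p_m\uparrow1$ of finite trace. If $\M$ is of type ${\rm I},$ we take each $p_m$ to be a sum of $m$ orthogonal abelian projections.

{\it Step 1. Choice of a row.} Set $\delta=(2+32A_0)^{-1}$ and fix $n$ with $\Delta_n>2A_1C^2/\delta.$ Write $\R=M_n\otimes\R_0,$ where $\R_0$ is a copy of $\R,$ and let $e_{kl}$ be the matrix units of $M_n.$ For $v\in\R_0,$ set
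$$x_{kl}(v)=\phi_n^{-1}T(e_{kl}\otimes v),\qquad y_{kl}(v)=n\phi_nT'(e_{kl}\otimes v).$$
Let $X_k^v$ and $Y_k^v$ be the corresponding sums \eqref{rows}. If $v$ is unitary, then $\E\,\tau(X_k^vY_k^v)=1.$ For any unitaries $v_1,\ldots,v_n\in\R_0,$ the family $(x_{kl}(v_k),y_{kl}(v_k))$ is a $C$-array, because
$$\sum a_{kl}e_{kl}\otimes v_k=\Big(\sum e_{kk}\otimes v_k\Big)(a\otimes1).$$

Call $k$ {\it singular} if, for every $\eps>0,$ some unitary $v$ satisfies $\int_0^\eps\mmu(X_k^v)\mmu(Y_k^v)>\delta.$ The same inequality then holds on some interval $(\eps',\eps)$ with $\eps'>0.$ Treating the singular indices one after another, we find unitaries $v_k$ and a lacunary family $W_k$ on which these integrals exceed $\delta.$ For the other indices, take $v_k=1$ and $W_k=\emptyset.$ By Proposition \ref{key} i), fewer than $n/2$ indices are singular.

Call $k$ {\it escaping} if, for every $m,$ some unitary $v$ satisfies $|\E\,\tau(p_m^\perp X_k^vp_m^\perp Y_k^v)|>\delta.$ By order continuity, $p_m^\perp$ can then be replaced by $p_{m'}-p_m$ for some $m'>m.$ Treating the escaping indices one after another, we obtain unitaries $v_k$ and pairwise orthogonal projections $P_k$ of this form. By Proposition \ref{key} ii), fewer than $n/2$ indices are escaping.

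Fix an index $k$ of neither kind, and let $\eps$ and $p=p_m$ witness this. Set
$$Z^v=X_k^v-p^\perp X_k^vp^\perp,\qquad W^v=Y_k^v-p^\perp Y_k^vp^\perp.$$
We have $\tau(Z^vW^v)=\tau(X_k^vY_k^v)-\langle X_k^v,Y_k^v\rangle_p.$ Also, $\mu(Z^v)\leq2\sigma_2\mu(X_k^v)$ and $\mu(W^v)\leq2\sigma_2\mu(Y_k^v).$ By Lemma \ref{decoupling}, for every unitary $v\in\R_0,$
\begin{equation}\label{good row}
\E\Big(\Re\,\tau(Z^vW^v)-2\int_0^\eps\mu(Z^v)\mu(W^v)\Big)\geq1-\delta-16A_0\delta=\frac12.
\end{equation}

{\it Step 2. We have $E(0,1)=F(0,1).$} Fix $N$ and let $u_{ab}$ be the matrix units of a unital copy of $M_N$ in $\R_0.$ Average the expression in brackets in \eqref{good row} over the unitaries $v=\sum r_au_{aa}.$ The result is a function of the Gaussian vector $g$ which is homogeneous of degree $2$ and has mean at least $\frac12.$ Hence, it is at least $\frac12$ at some point $g$ with $\|g\|_2^2=n.$ For this $g,$ set $z_a=Z^{u_{aa}}$ and $w_a=W^{u_{aa}}.$

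Condition ii) of Proposition \ref{dichotomy} holds by the choice of $g.$ Condition i) holds with a constant depending only on $C,$ $n$ and $\tau(p).$ Indeed, $\mu(e_{kl}\otimes v)\leq\mu(v),$ and
$$\|x-p^\perp xp^\perp\|_1\leq2\max\{1,\tau(p)\}\|x\|_G$$
for $G=E$ and for $G=E^\times.$ Since $F(0,1)\neq L_2(0,1),$ that proposition gives $E(0,1)=F(0,1).$

{\it Step 3. The algebra $\M$ is not of type ${\rm I}.$} Assume the contrary, so that $p$ is a sum of $m$ abelian projections. By \eqref{good row}, the sesquilinear form $B(u,v)=\E\,\tau(Z^uW^v)$ satisfies $\Re B(v,v)\geq\frac12$ on unitaries. The space $L_2(M_N,\tr)$ has an orthonormal basis of unitaries, and also the orthonormal basis $\sqrt Nu_{ab}.$ Computing the trace of $B$ in both bases, we get $N^{-2}\sum_{a,b}N\,\Re B(u_{ab},u_{ab})\geq\frac12.$ The form $B$ is an average over $l=1,\ldots,n.$ Hence, for some $l,$ the operators
$$\hat x_{ab}=\phi_N^{-1}x_{kl}(u_{ab}),\qquad\hat y_{ab}=N\phi_Ny_{kl}(u_{ab})$$
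satisfy
$$\frac12\leq\frac1{N^2}\sum_{a,b}\Big(|\tau(p\,\hat x_{ab}\hat y_{ab})|+|\tau(p\,\hat x_{ab}^*p^\perp\hat y_{ab}^*)|\Big).$$
Both $(\hat x_{ab},\hat y_{ab})$ and $(\hat x_{ab}^*p^\perp,\hat y_{ab}^*)$ are $C'$-arrays of size $N,$ with $C'$ independent of $N.$ By Proposition \ref{key} iii), $\frac12\leq2mA_1C'^2/\Delta_N.$ This is impossible, since the sequence $\Delta_N$ is unbounded.
\end{proof}

\subsection{Uniqueness of symmetric structure}

\begin{thm}\label{uniqueness} Let $E$ and $F$ be separable symmetric spaces and let $\M$ and $\N$ be semifinite von Neumann algebras such that $E(\M)\simeq F(\N).$
\begin{enumerate}[i)]
\item If neither $\M$ nor $\N$ is finite, then $\ell_E=\ell_F.$
\item If neither $\M$ nor $\N$ is of type ${\rm I},$ then $E(0,1)=F(0,1).$
\end{enumerate}
In particular, if $\M$ is a semifinite factor and $E(\M)\simeq F(\M),$ then $E(\M)=F(\M).$ Two separable symmetric ideals of compact operators are isomorphic as Banach spaces only if they coincide.
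\end{thm}

\begin{proof} i) Since $\N$ is not finite, $\C_F$ embeds complementably into $F(\N),$ and hence into $E(\M).$ By Theorem \ref{ideal theorem}, $\ell_F$ equals $\ell_E$ or $\ell_2.$ Likewise, $\ell_E$ equals $\ell_F$ or $\ell_2.$ In every case, $\ell_E=\ell_F.$ Assertion ii) follows in the same way from Theorem \ref{continuous theorem}.

For a finite-dimensional factor, there is nothing to prove. For a factor of type ${\rm I}_\infty,$ ${\rm II}_1$ or ${\rm II}_\infty,$ the space $E(\M)$ is determined by $\ell_E,$ by $E(0,1),$ or by both, respectively.
\end{proof}

\section{Appendix}

\subsection{An application to algebras of different types}

\begin{cor} Let $E$ and $F$ be separable symmetric spaces.
\begin{enumerate}[i)]
\item Let $\M$ be of type ${\rm II}_1$ and $\N$ of type ${\rm II}_\infty.$ If $E(\M)\simeq F(\N),$ then $F(0,1)=E(0,1)$ and $\ell_F=\ell_2,$ that is, $F=Z_E^2.$
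\item If $\M$ is of type ${\rm II}_1$ and $E(\M)\simeq\C_F,$ then $E(0,1)=L_2(0,1)$ and $\ell_F=\ell_2.$
\end{enumerate}
\end{cor}

\begin{proof} In both cases, $\C_F$ embeds complementably into $E(\M)$ and $\M$ is finite. Hence $\ell_F=\ell_2$ by Theorem \ref{ideal theorem}. The rest of i) is Theorem \ref{uniqueness} ii). In ii), $E(\R)$ embeds complementably into $F(B(H)),$ so Theorem \ref{continuous theorem} gives $E(0,1)=L_2(0,1).$
\end{proof}

\subsection{Marcinkiewicz ideals without uniqueness}

For a positive sequence $w$ decreasing to $0,$ the Marcinkiewicz ideal $\mathcal I_w$ consists of the compact operators $x$ whose singular values satisfy
$$\|x\|=\sup_j\frac{s_1(x)+\ldots+s_j(x)}{w(1)+\ldots+w(j)}<\infty.$$
It is fully symmetric, and its unit ball is closed in the weak operator topology.

\begin{ex} There is a continuum of pairwise different Marcinkiewicz ideals which are mutually isomorphic as Banach spaces.
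\end{ex}

\begin{proof} For each $\alpha\in(\frac13,\frac23),$ choose a sequence $\theta_k\in\{\frac13,\frac23\}$ whose averages tend to $\alpha$ and which contains every finite word in these two letters. A typical sequence of independent choices with mean $\alpha$ will do. Set $w(j)=2^{-(\theta_1+\ldots+\theta_k)}$ for $2^k\leq j<2^{k+1}.$ The sum $w(1)+\ldots+w(j)$ is comparable with $jw(j),$ so the norm of $\mathcal I_w$ is equivalent to $\sup_js_j(x)/w(j).$ Since $w(j)=j^{-\alpha+o(1)},$ different values of $\alpha$ give different ideals.

Let $w$ and $w'$ correspond to two such sequences $\theta$ and $\theta'.$ Let $\mathcal Y$ be the $\ell_\infty$-sum of the spaces $M_{2^n},$ each with the norm of $\mathcal I_{w'}.$ Taking upper left corners embeds $\mathcal I_{w'}$ into $\mathcal Y.$ The weak operator limit along an ultrafilter is a bounded left inverse of this embedding.

Choose $k_n$ such that $k_{n+1}>k_n+n$ and $\theta_{k_n+i}=\theta'_i$ for $1\leq i\leq n.$ Set $d_n=2^{k_n}.$ Then $w(d_nj)=w(d_n)w'(j)$ for $j\leq2^n.$ Define
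$$U(x_n)_{n\geq1}=\bigoplus_nw(d_n)\,x_n\otimes1_{d_n}.$$
Suppose that $s_j(x_n)\leq w'(j)$ for all $j$ and $n,$ and fix $J\in\mathbb N.$ The $n$-th block has no singular values greater than $w(J)$ if $d_n\geq J,$ and at most $\min\{J,2^nd_n\}$ of them otherwise. The total number is less than $2J.$ Since $w(J)\leq2w(2J),$ the operator $U:\mathcal Y\to\mathcal I_w$ is bounded.

Conversely, let $x\in\mathcal I_w.$ Compressing $x$ to the $n$-th block and taking the conditional expectation onto $M_{2^n}\otimes1_{d_n},$ we obtain an operator $w(d_n)x_n\otimes1_{d_n}$ of norm at most $\|x\|.$ Its singular value with index $d_nj$ is $w(d_n)s_j(x_n).$ Hence $s_j(x_n)\leq{\rm const}\cdot\|x\|w'(j),$ and $x\mapsto(x_n)$ is a bounded left inverse of $U.$

Thus, each of $\mathcal I_w,$ $\mathcal I_{w'}$ is isomorphic to a complemented subspace of the other. Each is isomorphic to its square, as one sees by identifying the range space $H$ with $H\oplus H.$ Pe{\l}czy\'nski's decomposition method gives $\mathcal I_w\simeq\mathcal I_w\oplus\mathcal I_{w'}\simeq\mathcal I_{w'}.$
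\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} B. Aminov, V. Chilin, {\it The uniqueness of the symmetric structure in ideals of compact operators}, Vladikavkaz. Mat. Zh. {\bf 20} (2018).
\bibitem{A1} J. Arazy, {\it Basic sequences, embeddings, and the uniqueness of the symmetric structure in unitary matrix spaces}, J. Funct. Anal. {\bf 40} (1981).
\bibitem{A2} J. Arazy, {\it Isomorphisms of unitary matrix spaces}, in: Banach space theory and its applications, Lecture Notes in Math. {\bf 991}, Springer, 1983.
\bibitem{AL} J. Arazy, J. Lindenstrauss, {\it Some linear topological properties of the spaces $C_p$ of operators on Hilbert space}, Compositio Math. {\bf 30} (1975).
\bibitem{DS} K. Davidson, S. Szarek, {\it Local operator theory, random matrices and Banach spaces}, in: Handbook of the geometry of Banach spaces I, North-Holland, 2001.
\bibitem{DDP} P. Dodds, T. Dodds, B. de Pagter, {\it Noncommutative K\"othe duality}, Trans. Amer. Math. Soc. {\bf 339} (1993).
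\bibitem{DPS} P. Dodds, B. de Pagter, F. Sukochev, {\it Noncommutative integration and operator theory}, Birkh\"auser, 2023.
\bibitem{FK} T. Fack, H. Kosaki, {\it Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. {\bf 123} (1986).
\bibitem{Fernique} X. Fernique, {\it Int\'egrabilit\'e des vecteurs gaussiens}, C. R. Acad. Sci. Paris {\bf 270} (1970).
\bibitem{GL} Y. Gordon, D. Lewis, {\it Absolutely summing operators and local unconditional structures}, Acta Math. {\bf 133} (1974).
\bibitem{HRS} U. Haagerup, H. Rosenthal, F. Sukochev, {\it Banach embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc. {\bf 163} (2003), no. 776.
\bibitem{HS} J. Huang, F. Sukochev, {\it Hermitian operators and isometries on symmetric operator spaces}, J. Eur. Math. Soc. {\bf 26} (2024).
\bibitem{HSY} J. Huang, F. Sukochev, Z. Yu, {\it Arazy-type decomposition theorem for bounded linear operators and commutators on the trace class}, arXiv:2602.09579.
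\bibitem{HSZ} J. Huang, F. Sukochev, D. Zanin, {\it Isomorphisms between symmetric spaces over infinite and finite von Neumann algebras}, arXiv:2608.18460.
\bibitem{JMST} W. Johnson, B. Maurey, G. Schechtman, L. Tzafriri, {\it Symmetric structures in Banach spaces}, Mem. Amer. Math. Soc. {\bf 19} (1979), no. 217.
\bibitem{Kalton} N. Kalton, {\it Lattice structures on Banach spaces}, Mem. Amer. Math. Soc. {\bf 103} (1993), no. 493.
\bibitem{KSZ} N. Kalton, F. Sukochev, D. Zanin, {\it Orbits in symmetric spaces, II}, Studia Math. {\bf 197} (2010).
\bibitem{Lewis} D. Lewis, {\it An isomorphic characterization of the Schmidt class}, Compositio Math. {\bf 30} (1975).
\bibitem{LT} J. Lindenstrauss, L. Tzafriri, {\it Classical Banach spaces I and II}, Springer, 1977 and 1979.
\bibitem{LPP} F. Lust-Piquard, G. Pisier, {\it Non commutative Khintchine and Paley inequalities}, Ark. Mat. {\bf 29} (1991).
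\bibitem{SZ} F. Sukochev, D. Zanin, {\it Orbits in symmetric spaces}, J. Funct. Anal. {\bf 257} (2009).
\bibitem{SZ2} F. Sukochev, D. Zanin, {\it Traces on symmetrically normed operator ideals}, J. Reine Angew. Math. {\bf 678} (2013).
\bibitem{TJ} N. Tomczak-Jaegermann, {\it The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$ $(1\leq p<\infty)$}, Studia Math. {\bf 50} (1974).
\end{thebibliography}

\end{document}
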